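\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator\vol{vol}
\DeclareMathOperator\sech{sech}
\newcommand\voct{v_{\mathrm{oct}}}
\newcommand\vtet{v_{\mathrm{tet}}}
\newcommand\Hil{\mathcal{H}}
\newcommand\E{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\title{Links of maximal volume density and maximal determinant density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a sequence of hyperbolic alternating links $K_n$ with crossing numbers $c(K_n)\to\infty$ satisfies
\[\frac{\vol(K_n)}{c(K_n)}\to\voct\quad\text{if and only if}\quad\frac{2\pi\log\det(K_n)}{c(K_n)}\to\voct,\]
and that both hold exactly when the diagrams converge locally to the square grid. We also construct knots of determinant 1 that satisfy the first condition, so the equivalence fails for general knots. This answers a question of Champanerkar, Kofman, and Purcell. The main step is a stability bound for the number of spanning trees of a planar graph, obtained by splitting the logarithm of a Kasteleyn determinant into one Hilbert transform pairing for each crossing.
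\end{abstract}

\section{Introduction}\label{sec:intro}
The volume $\vol(K)$ of a hyperbolic link $K$ is a geometric invariant, while its determinant $\det(K)$ is a combinatorial one. When $K$ is alternating, $\det(K)$ is the number $\tau(G)$ of spanning trees of the Tait graph $G$, which has a vertex for each shaded region of a checkerboard coloured alternating diagram and an edge for each crossing. Experiments suggest that the two invariants are closely related. Accounts of this relationship can be found in~\cite{CK,CKP}.

Let $C$ be Catalan's constant, and let $\voct=4C\approx3.6639$ and $\vtet\approx1.0149$ be the volumes of the regular ideal octahedron and tetrahedron. A classical bound of D.~Thurston (see~\cite{CKP}) states that $\vol(K)\leq\voct\,c(K)$, where $c(K)$ is the crossing number. The corresponding bound $2\pi\log\det(K)\leq\voct\,c(K)$ is equivalent to a 1996 conjecture of Kenyon~\cite{Ken96} on planar graphs, and Stoimenow~\cite{Sto} proved it with $\voct$ replaced by a constant of about $3.829$. A sequence of hyperbolic links $K_n$ with $c(K_n)\to\infty$ is called \emph{geometrically maximal} if $\vol(K_n)/c(K_n)\to\voct$, and \emph{diagrammatically maximal} if $2\pi\log\det(K_n)/c(K_n)\to\voct$.

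These notions are due to Champanerkar, Kofman, and Purcell~\cite{CKP}. They considered alternating diagrams in which almost all crossings lie in a single patch of the square grid, with the patches forming a F{\o}lner sequence. They proved that such links are diagrammatically maximal, and that they are also geometrically maximal if the diagrams contain no cycle of tangles~\cite[Theorems 1.4 and 1.5]{CKP}. They then asked whether the two notions are equivalent~\cite[Question 1.6]{CKP}.

Our main result shows that they are equivalent for alternating links, and describes all the maximal sequences. We regard a diagram as a 4-regular graph on the sphere. Diagrams $D_n$ \emph{converge locally to the square grid} if the following holds for every $R$: for a proportion $1-o(1)$ of the crossings of $D_n$, the ball of radius $R$ is isomorphic to a ball of radius $R$ in $\mathbb{Z}^2$, by a map preserving the cyclic order at each vertex.

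\begin{theorem}\label{thm:main}
Let $K_n$ be hyperbolic alternating links with reduced alternating diagrams $D_n$, and suppose $c(K_n)\to\infty$. Then, the following are equivalent.
\begin{enumerate}[label=\textup{\alph*)}]
\item\label{diag} $K_n$ is diagrammatically maximal.
\item\label{geom} $K_n$ is geometrically maximal.
\item\label{grid} $D_n$ converges locally to the square grid.
\end{enumerate}
\end{theorem}

For general knots the answer to the question is negative, as we prove in Section~\ref{sec:one}.

\begin{theorem}\label{thm:one}
There is a geometrically maximal sequence of hyperbolic knots, all of which have determinant~1.
\end{theorem}

The hardest part of Theorem~\ref{thm:main} is to extract any structure from a nearly maximal determinant. For this we prove a stability form of the inequality conjectured by Kenyon. Each crossing of a diagram $D$ has four \emph{corners}, and a region is a \emph{square} if it contains exactly four corners. Let $b(D)$ be the number of corners that do not lie in squares. We have not tried to optimise the constant $10^{-6}$ below.

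\begin{theorem}\label{thm:stable}
Let $D$ be a connected, prime, reduced diagram with $m\geq2$ crossings and Tait graph $G$. Then,
\[\log\tau(G)\leq\frac{2C}{\pi}\,m-10^{-6}\,b(D).\]
\end{theorem}

We do not know whether a diagrammatically maximal sequence of non-alternating links must be geometrically maximal.

\section{Main Result}
This section contains the proofs of Theorems~\ref{thm:stable} and~\ref{thm:main}, preceded by an outline and the tools we need.

\subsection{Proof sketch}
To prove Theorem~\ref{thm:stable}, we encode spanning trees as perfect matchings of a planar bipartite graph. These are counted by Kasteleyn's theorem.

\begin{lemma}[{see \cite[Section 3]{Ken}}]\label{lemma:kast}
Let $\Gamma$ be a connected, balanced, bipartite plane graph whose bounded faces are bounded by cycles. Its edges can be given signs so that a bounded face has an odd number of minus signs if and only if its length is divisible by 4. For any such signs, all perfect matchings of $\Gamma$ contribute with the same sign to the determinant of the signed, weighted bipartite adjacency matrix.
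\end{lemma}

We show that the generating polynomial of the height of a random matching at any one face has real roots, and that the roots at adjacent faces interlace. The roots then determine $\log\tau(G)$ exactly, as a sum of one term for each crossing. Each term is at most $2C/\pi$, and comes close to this only if each corner of the crossing is used with probability close to $1/4$. The probabilities in a region add up to 1, so most regions must be squares.

Having mostly square regions is weaker than~\ref{grid}, as it allows long thin tubes. For the determinant, we exclude tubes with the following result of Lyons.

\begin{lemma}[{\cite[Theorem 3.2]{Ly}}]\label{lemma:lyons}
Suppose finite connected graphs $G_n$ of bounded average degree, rooted uniformly at random, converge locally to a random infinite rooted graph $(G,o)$. Let $p_k$ be the probability that simple random walk on $G$ started at $o$ is at $o$ after $k$ steps. Then,
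\[\frac{\log\tau(G_n)}{|V(G_n)|}\to\E\Big[\log\deg(o)-\sum_{k\geq1}\frac{p_k}k\Big].\]
For the square lattice, the right-hand side equals $4C/\pi$.
\end{lemma}

For the volume, we obtain~\ref{grid} from the decomposition into bipyramids used by Adams~\cite{A17}. For the converse we cut along both checkerboard surfaces. This idea is due to Agol and was developed in~\cite{CKP,CKP2}. We then use Dehn filling to separate the result into explicit right-angled polyhedra.

We use the Gromov norm $\|N\|$ of a compact orientable 3-manifold $N$ whose boundary consists of tori~\cite{Gr,So,Th}. It equals $\vol(N)/\vtet$ if $N$ is hyperbolic, and vanishes on graph manifolds. It is unchanged by cutting along spheres and capping off. It is subadditive under gluing along tori, so it does not increase under Dehn filling, and it is additive over the JSJ decomposition. If $\Sigma\subset N$ is a properly embedded surface, let $N_\Sigma$ be the manifold obtained by cutting $N$ along $\Sigma$ and doubling along the new boundary.

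\begin{lemma}\label{lemma:AST}
If $N$ is irreducible, and $\Sigma$ is $\pi_1$-injective with no sphere or disc components, then $\|N\|\geq\frac12\|N_\Sigma\|$.
\end{lemma}
\begin{proof}
For hyperbolic $N$, this is a theorem of Agol, Storm, and Thurston~\cite[Theorem 9.1]{AST}. In general, we may assume that $\Sigma$ is two-sided, by passing to the frontier of a regular neighbourhood of each one-sided component. Isotope $\Sigma$ to meet the JSJ tori minimally, so that it meets each piece in a $\pi_1$-injective surface. Then, $N_\Sigma$ is obtained by gluing the corresponding doubles of the pieces along tori. In a Seifert fibred piece, each component of the surface is vertical, horizontal, or boundary parallel, so the double is a graph manifold. The lemma follows from the hyperbolic case and subadditivity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stable}}
\begin{proof}[Proof of Theorem~\ref{thm:stable}]\mbox{}

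\medskip
\textbf{I. States and heights}

We call the edges of $D$ \emph{arcs}. Fix an arc $s_0$, and \emph{star} the two regions next to it. An arc is \emph{outer} if it borders a starred region, and \emph{inner} otherwise. Let $\Gamma$ be the bipartite plane graph whose vertices are the crossings and the unstarred regions, and whose edges are the corners in unstarred regions. Its bounded faces are 4-cycles, one for each inner arc. A \emph{state} is a perfect matching of $\Gamma$.

States are in bijection with spanning trees of $G$~\cite{Kau,KPW}: orient a tree and its dual tree towards the starred regions, and at each crossing take the corner at the tail of the corresponding edge. As $D$ is prime and reduced, $G$ and its dual are loopless and have no cut vertices. Hence, $\Gamma$ is connected. Also, every edge of $\Gamma$ lies in some state, since any unstarred region can be made a leaf attached by any prescribed edge. No edge lies in all states, since every region has at least two corners.

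If a corner $\kappa$ lies between arcs $s$ and $t$, in anticlockwise order around its crossing, write $\kappa:s\to t$. This makes the arcs into the vertices of a directed plane graph. Its faces are directed cycles, one around each crossing and one inside each region.

Fix a state $M_0$, and let $\ell_\kappa=\mathbf 1[\kappa\in M_0]$. For any state $M$, the numbers $\mathbf 1[\kappa\in M]-\ell_\kappa$ sum to zero around each of these faces. Thus, there is a unique integer \emph{height function} $h$ on the arcs with $h(s_0)=0$ and
\begin{equation}\label{eq:height}
h(s)-h(t)+\ell_\kappa=\mathbf 1[\kappa\in M]\qquad\text{for every }\kappa:s\to t.
\end{equation}
It vanishes on the outer arcs. Conversely, an integer function with $h(s_0)=0$ is a height function whenever the left-hand side of~\eqref{eq:height} is always non-negative, by summing around each face. So height functions are closed under pointwise minimum, and we can choose $M_0$ so that they are all non-negative.

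Give the edges of $\Gamma$ weights. For an inner arc $s$, the two corners leaving $s$ are opposite edges of the corresponding 4-cycle, as are the two corners entering $s$. Let $X_s$ be the product of the weights of the former divided by the product of the weights of the latter. By~\eqref{eq:height} and Lemma~\ref{lemma:kast}, the determinant of the signed, weighted adjacency matrix $\mathsf K$ is, up to sign, the weight of $M_0$ times
\[Z(X)=\sum_h\prod_{s\text{ inner}}X_s^{h(s)}.\]
We can multiply a single $X_s$ by $\lambda$ as follows. Take a path of faces from $s$ to the outer face, and multiply each edge it crosses by $\lambda$ or $\lambda^{-1}$, according to the side on which the crossing of $D$ lies. In particular, every choice of non-zero $X_s$ occurs. For positive $X$, let $\E$ be expectation for a state chosen with probability proportional to its weight, and set
\[A_s(\lambda)=\E\big[\lambda^{h(s)}\big].\]

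\medskip
\textbf{II. Real roots and interlacing}

The next claim is an annular form of the Harnack property of dimer spectral curves~\cite{KO}. We give a direct proof.

\begin{claim}\label{claim:real}
For all positive $X$, the roots of $A_s$ are real and negative. For some positive $X$, they are simple.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:real}]
We may assume that $s$ is inner. Give each corner $\kappa$ length $\ell_\kappa$, let $\delta$ be the directed distance, and let $d=\delta(s_0,s)$. Then, $h(s)$ takes the values $0,\ldots,d$, and the least height function with $h(s)=k$ is $t\mapsto\max\{0,k-\delta(t,s)\}$. Let $\nu_k$ be its sum over all arcs. The increments $\nu_{k+1}-\nu_k=|\{t:\delta(t,s)\leq k\}|$ are strictly increasing for $0\leq k<d$, since $\delta(\cdot,s)$ takes every value in $\{0,\ldots,d\}$.

If all the variables equal a small $\varepsilon$, then the coefficient of $\lambda^k$ in $A_s$ is $(1+O(\varepsilon))\varepsilon^{\nu_k}$. So each term dominates the others at a suitable point $\lambda=-\varepsilon^{-\theta}$, and $A_s$ has $d$ distinct negative roots.

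Now let $X$ be arbitrary and positive, and let $\lambda_1,\ldots,\lambda_d$ be the roots. For odd $n$, lift $\Gamma$ to the $n$-fold cyclic cover of the sphere branched in the face $s$ and in the outer face. The lifted signs satisfy the condition in Lemma~\ref{lemma:kast}. Let $\mathsf K(\lambda)$ be $\mathsf K$ with $X_s$ multiplied by $\lambda$ as above. Under the deck group, the lift of $\mathsf K(\lambda)$ splits into the blocks $\mathsf K(\zeta\lambda)$ with $\zeta^n=1$. Therefore, all coefficients of $\prod_{\zeta^n=1}A_s(\zeta\lambda)$ have the same sign.

This product is a polynomial of degree $d$ in $\lambda^n$ with roots $\lambda_i^n$, so $|\arg(\lambda_i^n)|\geq\pi/d$ for all odd $n$. It follows that $\arg\lambda_i$ is a rational multiple of $\pi$. Along a path of positive weights, the roots are non-zero and move continuously, so their arguments are constant, and hence equal to $\pi$.
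\end{proof}

Thus, $A_s(\lambda)=\prod_{x\in R_s}(1-x+x\lambda)$ for a multiset $R_s\subset(0,1)$, and $\E[h(s)]=\sum_{x\in R_s}x$. For $y\in(0,1)$ and $\kappa:s\to t$, define
\[N_s(y)=|\{x\in R_s:x>y\}|,\qquad\chi_\kappa(y)=N_s(y)-N_t(y)+\ell_\kappa.\]
The functions $\chi_\kappa$ sum to 1 around each crossing and in each unstarred region, and they vanish in the starred regions. We ignore their values at the finitely many points of the sets $R_s$.

\begin{claim}\label{claim:interlace}
Every $\chi_\kappa$ takes values in $\{0,1\}$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:interlace}]
It suffices to prove $\chi_\kappa\geq0$ for each edge $\kappa:s\to t$ of $\Gamma$. Let $\Omega=\mathbb C\setminus(-\infty,0]$. Write $A_t=B_0+B_1$, where $B_1$ is the contribution of the states containing $\kappa$. Both polynomials are non-zero, and $\lambda^{\ell_\kappa}A_s=B_0+\lambda B_1$.

Multiplying the weight of $\kappa$ by $a>0$ and applying Claim~\ref{claim:real}, we see that $B_0+aB_1$ and $B_0+a\lambda B_1$ have no zeros in $\Omega$. By Hurwitz's theorem, neither do $B_0$ and $B_1$. Hence, $g=B_1/B_0$ and $\lambda g$ both map $\Omega$ into $\Omega$. By continuity, principal arguments satisfy $\arg(\lambda g)=\arg\lambda+\arg g$.

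Let $\lambda$ tend to $1-1/y<0$ from the upper half-plane. Then, $\limsup\arg g\leq0$ and $\liminf\arg(\lambda g)\geq0$. Since $\arg(1+w)$ lies between $0$ and $\arg w$ for $w\in\Omega$, we get
\[\liminf\big(\arg(1+\lambda g)-\arg(1+g)\big)\geq0.\]
The expression in brackets is the continuous argument of $\lambda^{\ell_\kappa}A_s/A_t$ that vanishes at $\lambda=1$. It tends to $\pi\chi_\kappa(y)$.
\end{proof}

\medskip
\textbf{III. An exact formula for $\log\tau(G)$}

The operator $\Hil u(y)=\mathrm{p.v.}\int_0^1u(x)(y-x)^{-1}\,\mathrm dx$ is bounded and antisymmetric on $L^2(0,1)$. At a crossing $c$, let the arcs be $s_1,\ldots,s_4$ in anticlockwise order. Write $\chi_j$ for the function of the corner $s_j\to s_{j+1}$, with indices modulo 4, and define
\[I_c=\frac12\sum_{j=1}^4\langle\chi_j,\Hil\chi_{j+1}\rangle=\frac14\langle v,\Hil u\rangle,\]
where $u=\chi_1+\chi_2-\chi_3-\chi_4$ and $v=\chi_1-\chi_2-\chi_3+\chi_4$.

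\begin{claim}\label{claim:formula}
For all positive $X$,
\[\log Z(X)-\sum_{s\text{ inner}}\E[h(s)]\log X_s=\sum_cI_c.\]
In particular, $\log\tau(G)=\sum_cI_c$ when every $X_s$ equals 1.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:formula}]
Call $X$ \emph{generic} if each $A_s$ has simple roots, and $A_s$ and $A_t$ have no common root whenever $s$ and $t$ are joined by a corner. We first show that this holds outside the zero set of a non-zero polynomial. For simplicity of the roots, this follows from Claim~\ref{claim:real}.

As a polynomial in the edge weights, $\det\mathsf K$ involves every variable, and is homogeneous of degree one in the variables at each vertex. In any factorisation, the variables at a vertex therefore all belong to the same factor. Since $\Gamma$ is connected, $\det\mathsf K$ is irreducible. So $Z$ is an irreducible Laurent polynomial, and so is the polynomial $Z_s(X,\lambda)$ obtained by replacing $X_s$ with $\lambda X_s$. If inner arcs $s,t$ are joined by a corner, then $Z_s\neq Z_t$, because that corner lies in some but not all states. Both have constant term 1, so they are coprime, and their resultant in $\lambda$ is non-zero.

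Now let $X$ be generic, let $y\in R_s$, and let $\lambda=1-1/y$, so that $A_s(\lambda)=0$. For each of the four corners $\kappa$ at $s$, put $B_\kappa=\E[\lambda^{h(s)}\mathbf 1[\kappa\in M]]$. By~\eqref{eq:height},
\[A_t(\lambda)=\lambda^{\ell_\kappa-1}(1-\lambda)B_\kappa\quad\text{if }\kappa:s\to t,\qquad A_t(\lambda)=\lambda^{-\ell_\kappa}(\lambda-1)B_\kappa\quad\text{if }\kappa:t\to s.\]
Up to a common factor, $B_\kappa$ is the entry of $\mathsf K(\lambda)$ at $\kappa$ times its cofactor. As $\mathsf K(\lambda)$ is singular, its matrix of cofactors has rank at most one. This gives the following case of Kuo's condensation identity~\cite{Kuo}:
\[\prod_{\kappa\text{ leaving }s}B_\kappa=-\lambda X_s\prod_{\kappa\text{ entering }s}B_\kappa.\]
If $n_s$ is the sum of $\ell_\kappa$ over the four corners at $s$, we deduce that
\[\prod_{s\to t}A_t(\lambda)=-X_s\lambda^{n_s-1}\prod_{t\to s}A_t(\lambda).\]
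Direct integration gives $\log|A_t(\lambda)|=-\Hil N_t(y)$ and $\log|\lambda|=-\Hil1(y)$. Taking logarithms of absolute values, we obtain
\begin{equation}\label{eq:root}
\Hil\Big(\sum_{\kappa\text{ at }s}\chi_\kappa-1\Big)(y)=\log X_s.
\end{equation}

Up to additive constants, $u=2(N_{s_1}-N_{s_3})$ and $v=2(N_{s_4}-N_{s_2})$. So $I_c$ is a continuous function of the points of the sets $R_s$, and is smooth when $X$ is generic. For $y\in R_{s_1}$,
\[\frac{\partial I_c}{\partial y}=-\frac12\Hil v(y)=-\Hil\Big(\chi_4+\chi_1-\frac12\Big)(y),\]
and the same holds at the other arcs by cyclic symmetry. Adding the terms from the two ends of $s$ and using~\eqref{eq:root}, the derivative of $\sum_cI_c$ with respect to any $y\in R_s$ is $-\log X_s$. Hence, both sides of the claimed identity have differential $-\sum_s\log X_s\,\mathrm d\E[h(s)]$ at generic points.

A segment joining two generic points contains only finitely many other points that are not generic, so by continuity the two sides differ by a constant. If all the variables equal $\varepsilon\to0$, then the left-hand side tends to 0. All points of all $R_s$ also tend to 0, so $u$ and $v$ tend to constants in $L^2$, and $I_c\to0$ by antisymmetry. Thus, the constant is 0.
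\end{proof}

\medskip
\textbf{IV. The contribution of one crossing}

By Claim~\ref{claim:interlace}, $u$ and $v$ take only the values $\pm1$. We estimate their pairing by composing with a harmonic function on a strip, in the manner of the classical sharp inequalities for conjugate functions~\cite{Da,SW}.

\begin{claim}\label{claim:local}
Let $u,v:(0,1)\to\{\pm1\}$ be step functions, and let $\alpha=\int u$, $\beta=\int v$, $\gamma=\int uv$. Then,
\[\langle v,\Hil u\rangle\leq\frac{8C}\pi-\frac1{14}\max\{|\alpha|,|\beta|,|\gamma|\}^3.\]
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:local}]
Let $\psi(a)=\frac1{2\pi}\int_{\mathbb R}|a+y|\sech(y/2)\,\mathrm dy$. This function is even, with $\psi(0)=8C/\pi$ and $\psi''(a)=\frac1\pi\sech(a/2)$. For real $t$, let $\Psi_t$ be the Poisson integral on the strip $|\operatorname{Im}w|<\pi$ with boundary values
\[\Psi_t(a-i\pi)=|a+t|,\qquad\Psi_t(a+i\pi)=|a-t|.\]
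Then, $\Psi_t(-w)=\Psi_t(w)$. For real $a$, convexity gives
\[\Psi_t(a)=\tfrac12\big(\psi(t+a)+\psi(t-a)\big)\geq\psi(t)=\Psi_t(0).\]

The function $f(z)=\int_0^1u(x)(z-x)^{-1}\,\mathrm dx$ maps the upper half-plane into the strip. Its boundary values are $\Hil u-i\pi u$ on $(0,1)$, and are real outside $[0,1]$. The harmonic function $\phi=\Psi_t\circ f-\psi(t)$ is continuous up to the boundary, apart from finitely many logarithmic singularities. As $\Psi_t$ is even, $\phi(z)=O(|z|^{-2})$ at infinity. So $\phi$ is the Poisson integral of its boundary values, and $\int_{\mathbb R}\phi=\lim_{y\to\infty}\pi y\phi(iy)=0$. Therefore,
\begin{equation}\label{eq:strip}
\langle v,\Hil u\rangle+t\gamma\leq\int_0^1|\Hil u+tu|=\psi(t)-\int_{\mathbb R\setminus[0,1]}\big(\Psi_t(f(x))-\psi(t)\big)\,\mathrm dx,
\end{equation}
where the last integrand is non-negative. Since $\psi(t)\leq\psi(0)+t^2/(2\pi)$, the choice $t=\pi\gamma$ gives $\langle v,\Hil u\rangle\leq8C/\pi-\pi\gamma^2/2$.

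Next take $t=0$, suppose $\alpha\neq0$, and write $z=x-1/2$. For $|z|\geq1$ we have $|f(x)-\alpha/z|\leq1/(2z^2)$, so $|f(x)|\geq|\alpha|/(2|z|)$ for $|z|\geq1/|\alpha|$. Also, $\psi(a)-\psi(0)\geq a^2/7$ for $|a|\leq1/2$. Thus, the last integral in~\eqref{eq:strip} is at least
\[2\int_{1/|\alpha|}^\infty\frac{\alpha^2}{28z^2}\,\mathrm dz=\frac{|\alpha|^3}{14}.\]
The same bound holds with $\beta$, since $\langle v,\Hil u\rangle=\langle-u,\Hil v\rangle$.
\end{proof}

\medskip
\textbf{V. Summing over regions}

Set every $X_s$ equal to 1, and let $p_\kappa=\int_0^1\chi_\kappa$. At a crossing, the four functions $\chi_\kappa$ are $(1\pm u)(1\pm v)/4$, so $|4p_\kappa-1|\leq3\max\{|\alpha|,|\beta|,|\gamma|\}$. By Claim~\ref{claim:local}, $I_c\leq2C/\pi-|4p_\kappa-1|^3/1512$ for each corner $\kappa$ of $c$. Averaging over the four corners and using Claim~\ref{claim:formula},
\[\log\tau(G)\leq\frac{2C}\pi m-\frac1{6048}\sum_\kappa|4p_\kappa-1|^3.\]
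In an unstarred region with $k\neq4$ corners, the mean of $4p_\kappa-1$ is $(4-k)/k$, whose absolute value is at least $1/5$. In a starred region, the mean is $-1$. By convexity, the sum above is at least $b(D)/125$. As $6048\cdot125<10^6$, the theorem follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By standard facts on alternating links~\cite{Li}, $D_n$ is connected and prime, it has $m_n=c(K_n)$ crossings, and $\det(K_n)=\tau(G_n)$ for its Tait graph $G_n$.

\medskip
\textbf{I. Diagrams with mostly square regions}

Suppose $b(D_n)=o(m_n)$, as is the case under~\ref{grid}. Root $D_n$ at a uniformly random shaded corner. Every subsequence has a further subsequence along which these rooted diagrams, with their cyclic orders and shadings, converge locally. The limit is almost surely infinite, connected, and 4-regular, and all its regions are squares. Gluing in unit squares gives a complete, flat, oriented surface. So the limit is $\mathbb Z^2/\Lambda$, for a random group $\Lambda$ of translations preserving the shading. Condition~\ref{grid} holds if and only if $\Lambda$ is almost surely trivial in every such limit.

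\medskip
\textbf{II. The equivalence of~\ref{diag} and~\ref{grid}}

By Theorem~\ref{thm:stable}, \ref{diag} also implies $b(D_n)=o(m_n)$, so we may assume this. Then, $G_n$ has $m_n/2+o(m_n)$ vertices, and all but $o(m_n)$ of them have degree 4. Along a subsequence as in Step I, $G_n$ converges locally to the Tait graph of $\mathbb Z^2/\Lambda$, which is the quotient of a square lattice by $\Lambda$.

The return probabilities of this quotient are at least those of the square lattice, and some are strictly larger if $\Lambda$ is non-trivial. By Lemma~\ref{lemma:lyons}, $2\pi\log\tau(G_n)/m_n$ converges along the subsequence to a number at most $4C=\voct$, with equality exactly when $\Lambda$ is almost surely trivial.

\medskip
\textbf{III. From~\ref{geom} to~\ref{grid}}

The complement of $K_n$ is the union of two ideal polyhedra $P^+$ and $P^-$~\cite[Chapter 11]{Pu}. Each is a ball with $D_n$ drawn on its boundary and the crossings removed. Corresponding faces are glued, and edges are identified in fours. We do not collapse bigons.

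Coning each polyhedron from an interior point gives one bipyramid for each region, which we divide into tetrahedra around its axis. In the universal cover, send the cusps to their parabolic fixed points, and send the cone points equivariantly to generic points of $\partial\mathbb H^3$. The volume of $K_n$ is then the sum of the signed volumes of the resulting ideal tetrahedra~\cite{Fr}.

Fix a lift of $P^+$, with its cone point at $\infty$ and each crossing $c$ at $z_c\in\mathbb C$. For a region $r$ with crossings $c_1,\ldots,c_k$ in cyclic order, let $z_r$ be the other apex of its bipyramid. With a suitable orientation,
\[\vol(K_n)=\sum_rV_r,\qquad V_r=\sum_{j=1}^k\mathcal L(w_j),\qquad w_j=\frac{z_{c_{j+1}}-z_r}{z_{c_j}-z_r},\]
where $\mathcal L$ is the Bloch--Wigner dilogarithm. We always have $V_r\leq k\vtet$. Moreover, $V_r=0$ if $k=2$, and $V_r\leq2\vtet$ if $k=3$ by the five-term relation.

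Suppose $k=4$ and $V_r>3\vtet$. Then, all $w_j$ lie in the upper half-plane, and their arguments sum to $2\pi$. For $\theta\in(0,\pi)$, the function $\mathcal L(\rho e^{i\theta})$ is uniquely maximised at $\rho=1$, and $\mathcal L(e^{i\theta})$ is strictly concave. Hence, $V_r\leq4\mathcal L(i)=\voct$, with equality only if every $w_j=i$. Since $\mathcal L$ is continuous on the Riemann sphere and vanishes on $\mathbb R\cup\{\infty\}$, compactness shows that $V_r\to\voct$ forces every $w_j\to i$.

Put $\varepsilon_r=\voct+\frac32(k-4)-V_r$. These bounds give $\varepsilon_r\geq0$, and $\varepsilon_r\geq k/100$ when $k\neq4$. There are $m_n+2$ regions and $4m_n$ corners, so~\ref{geom} implies
\[\sum_r\varepsilon_r=\voct(m_n+2)-12-\vol(K_n)=o(m_n).\]
In particular, $b(D_n)=o(m_n)$.

Suppose that $\Lambda$ is non-trivial with positive probability in some limit from Step I. Then, for some fixed $R$, a positive proportion of crossings are the image of the origin under an orientation preserving local isomorphism $\varphi$ from the grid $[-R,R]^2$ to $D_n$ that is not injective on vertices. Each region is covered by a bounded number of these maps, so we can choose $\varphi$ such that $\varepsilon_r=o(1)$ for all regions it covers. Under $x\mapsto z_{\varphi(x)}$, each unit square then goes to a quadrilateral whose shape tends to that of a positively oriented square. Up to similarities, these maps therefore converge to the identity on the grid. So they are injective for large $n$, a contradiction.

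\medskip
\textbf{IV. A lower bound for the volume}

Let $D$ be any checkerboard coloured diagram, possibly disconnected. Draw it on the boundary of a ball, and remove small neighbourhoods of the crossings. Double this along the shaded faces, then double the result along the unshaded faces. We obtain a 3-manifold $Y(D)$ with one boundary torus for each crossing.

\begin{claim}\label{claim:double}
$\vol(K_n)\geq\frac12\vtet\|Y(D_n)\|$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:double}]
Let $N$ be the exterior of $K_n$, let $\Sigma$ be the union of the shaded faces, and let $N'=N_\Sigma$. Let $\Sigma'\subset N'$ be the union of the unshaded faces. Each component of $\Sigma'$ is a sphere with at least two holes.

Both $N$ and $N'$ are glued from truncated copies of $P^\pm$, with four around each edge. Each therefore deformation retracts to its dual square complex, and the surfaces retract to hyperplanes. The link of each vertex is the planar dual of $D_n$. This graph is bipartite, and is simple since $D_n$ is prime. So both complexes are non-positively curved~\cite{BH}. It follows that $N$ and $N'$ are aspherical, hence irreducible, and that $\Sigma$ and $\Sigma'$ are $\pi_1$-injective. Finally, $N'_{\Sigma'}$ consists of two copies of $Y(D_n)$, so two applications of Lemma~\ref{lemma:AST} give $\|N\|\geq\frac12\|Y(D_n)\|$.
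\end{proof}

Deleting or contracting an edge of the Tait graph smooths a crossing of $D$. This changes $Y(D)$ by a Dehn filling, as the four copies of the restored neighbourhood form a solid torus. If a circle separates $D$ into $D'$ and $D''$, then the disc it bounds in the ball gives two spheres in $Y(D)$. Cutting along them and capping off yields $Y(D')\sqcup Y(D'')$. Thus, as a function of the plane Tait graph, $\|Y(D)\|$ is monotone under taking minors and additive over components.

\medskip
\textbf{V. From~\ref{grid} to~\ref{geom}}

In the upper half-space model, take shaded hemispheres of radius $1/2$ centred at the points of $\mathbb Z^2$, and unshaded ones centred at the points of $(\mathbb Z+\frac12)^2$. For $k\geq2$, let $P_k$ be the set of points lying above $[\frac12,k+\frac12]\times[0,k]$ and outside all the hemispheres. This is a right-angled ideal polyhedron. Above the Voronoi cell of each centre, which has area $1/2$, lies half of a regular ideal octahedron, so $\vol(P_k)=k^2\voct$. If $D^{(k)}$ is the 1-skeleton of $P_k$, then $Y(D^{(k)})$ is hyperbolic with volume $4k^2\voct$.

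The Tait graph of $D^{(k)}$ consists of a grid with $k$ columns and $k+1$ rows, a vertex joined to the whole left column, a vertex joined to the whole right column, and an edge between these two vertices. It is a minor of the $L\times L$ grid, where $L=k+2$.

We claim that under~\ref{grid}, $G_n$ contains $(1-o(1))m_n/(2L^2)$ disjoint $L\times L$ grids, each embedded in the standard way. Fix $\varepsilon>0$. By the planar separator theorem~\cite{LT}, we can delete at most $\varepsilon m_n$ vertices of $G_n$ so that every remaining component has at most $k_\varepsilon$ vertices. All but $o(m_n)$ remaining vertices lie in a component containing a vertex whose $(k_\varepsilon+4L)$-ball is a ball of the square lattice.

For each such component, tile the lattice with $L\times L$ boxes and keep those contained in the component. Any vertex of the component that is missed lies within distance $2L$ of a deleted vertex whose $2L$-ball is a lattice ball. So at most $(4L+1)^2\varepsilon m_n$ vertices are missed in total. As $\varepsilon$ is arbitrary, the claim follows.

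By Step IV,
\[\vol(K_n)\geq\frac12\cdot(1-o(1))\frac{m_n}{2(k+2)^2}\cdot4k^2\voct.\]
Letting $k\to\infty$ and using $\vol(K_n)\leq\voct m_n$ gives~\ref{geom}.
\end{proof}

\section{Knots of determinant one}\label{sec:one}
We now turn to Theorem~\ref{thm:one}. We place a weaving braid next to its inverse, and stop them from cancelling with a short braid that the determinant does not detect. Brock and Dunfield~\cite{BD} used homologically trivial mapping classes in a similar way to construct homology spheres with prescribed geometry. We need two facts from hyperbolic geometry.

Let $S$ be an open disc with punctures $1,\ldots,p$. For $2\leq j\leq p-1$, let $c_j$ be the round curve enclosing the first $j$ punctures. These curves form a pants decomposition $\mathcal P$. Say that a braid $f$ \emph{moves} $\mathcal P$ if no curve of $f(\mathcal P)$ is isotopic to a curve of $\mathcal P$. The first fact is a standard consequence of Thurston's hyperbolisation theorem and the rigidity of thrice-punctured spheres.

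\begin{lemma}[{see \cite{A85,KMS}}]\label{lemma:blocks}
If $f$ moves $\mathcal P$, then $(S\times[0,1])\setminus(\mathcal P\times\{0\}\cup f(\mathcal P)\times\{1\})$ has a hyperbolic structure with totally geodesic boundary, of finite volume $V(f)=V(f^{-1})$. Suppose $f_1,\ldots,f_r$ all move $\mathcal P$. Then, the link formed by the closure of $f_1\cdots f_r$, the braid axis, and a copy of $\mathcal P$ after each factor is hyperbolic, with volume $\sum_iV(f_i)$.
\end{lemma}

\begin{lemma}[{\cite[Theorem 1.1]{FKP}}]\label{lemma:FKP}
Let $N$ be a finite volume hyperbolic 3-manifold, with disjoint horoball neighbourhoods of some of its cusps. On the boundary of each, choose a slope of length at least $\ell>2\pi$. Then, the Dehn filling along these slopes is hyperbolic, with volume at least $(1-(2\pi/\ell)^2)^{3/2}\vol(N)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $p\geq7$ be odd, and let $q>p$ be an integer not divisible by $p$. In the braid group on $p$ strands, put
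\[w=\sigma_1\sigma_2^{-1}\sigma_3\cdots\sigma_{p-1}^{-1},\qquad\rho=\sigma_1\cdots\sigma_{p-1},\qquad t_j=(\sigma_1\cdots\sigma_{j-1})^j\quad(2\leq j\leq p).\]
The closure of $w^q$ is the weaving link $W(p,q)$, and the closure of $\rho$ is the unknot. Let $g$ be the square of the Dehn twist about a curve $c$ enclosing exactly the punctures $1,p-1,p$. Then, $g$ is conjugate to $t_3^2$.

The braids $w^q$, $w^{-q}$, and $\rho$ permute the punctures by non-trivial cyclic shifts, so they move $\mathcal P$. The sets of punctures enclosed by $c$ and $c_j$ intersect and are not nested, so the intersection number $i(c,c_j)$ is positive. Hence, $i(g(c_j),c_j)=2i(c,c_j)^2>0$, and $g$ also moves $\mathcal P$.

Let $N$ be the link complement given by Lemma~\ref{lemma:blocks} for $w^q,g,w^{-q},\rho$. The link complement given by $w^q$ alone has $S^3\setminus W(p,q)$ as a Dehn filling, so
\[\vol(N)\geq2V(w^q)\geq2\vol(W(p,q)).\]

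Filling a copy of $c_j$ along a slope $\mu+k\lambda$, where $\mu$ is the meridian and $\lambda$ is a suitably oriented longitude, inserts $t_j^k$ into the braid. The same filling on the axis inserts $t_p^k$. By the Margulis lemma, the cusps of $N$ have disjoint neighbourhoods on which every slope has length at least an absolute constant. So on each cusp, only $O(p)$ of the slopes $\mu+k\lambda$ have length less than $p$.

We can therefore choose integers $k_j,k_j'$ and an even integer $e$, all of size $O(p)$, with the following property. If $T=\prod_{j=2}^{p-1}t_j^{k_j}$ and $T'=\prod_{j=2}^{p-1}t_j^{k_j'}$, then the complement of the closure $K$ of
\[f=w^q\,(TgT^{-1})\,w^{-q}\,(T'\rho T'^{-1})\,t_p^e\]
is a filling of $N$ along slopes of length at least $p$. By Lemma~\ref{lemma:FKP}, $K$ is hyperbolic and
\begin{equation}\label{eq:fill}
\vol(K)\geq2\big(1-(2\pi/p)^2\big)^{3/2}\vol(W(p,q)).
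\end{equation}
Also, $c(K)\leq2q(p-1)+C_p$, where $C_p$ depends only on $p$.

Since $g$ and the $t_j$ are pure braids, $f$ has the same permutation as $\rho$, so $K$ is a knot. Let $B$ be the reduced Burau representation evaluated at $-1$. As $p$ is odd, $\det(K)=|\det(I-B(f))|$ and $B(t_p)=-I$~\cite{Bi}. On three strands, the unreduced Burau representation at $-1$ is the direct sum of the trivial and the reduced ones, and $t_3$ acts on these as $1$ and $-I$. So $t_3^2$ acts trivially, on any number of strands, and $B(g)=I$. Thus, $B(f)$ is conjugate to $B(\rho)$, which gives $\det(K)=1$.

Finally, let $p\to\infty$, and choose $q\geq C_p$. The links $W(p,q)$ have $q(p-1)$ crossings and are geometrically maximal, by~\cite{CKP} or Theorem~\ref{thm:main}. By~\eqref{eq:fill}, $\vol(K)\to\infty$ and $\vol(K)\geq(1-o(1))\voct\,c(K)$. Since $\vol(K)\leq\voct\,c(K)$, these knots form a geometrically maximal sequence.
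\end{proof}

\end{document}
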